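# Chevalley models of spherical varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every spherical variety over $\overline{\mathbb Q}$ has a model over $\mathbb Z[1/2]$ whose geometric fibres are spherical with the same combinatorial invariants. Such a model exists over $\mathbb Z$ if and only if no spherical root is of type N. The models preserve smoothness and completeness, and their fibres in positive characteristic are $F$-regular.

## 1. Introduction

Let $G$ be a split reductive group over $\mathbb Z$, with Borel subgroup $B=TU$, root system $\Phi$ and simple roots $S$. A normal $G$-variety $X$ over an algebraically closed field is *spherical* if $B$ has an open orbit. Its invariants are:

- the lattice $\Lambda$ of weights of rational $B$-eigenfunctions;
- the valuation cone $\mathcal V\subset N=\operatorname{Hom}(\Lambda,\mathbb Q)$;
- the colors $D$, each with a functional $\rho(D)\in N$ and a set of simple roots that move it;
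- the colored fan.

The *spherical roots* are the primitive outer normals in $\Lambda$ to the facets of $\mathcal V$. They form a set $\Sigma$.

In characteristic zero these invariants classify spherical varieties [K1, Lu2, Lo, BP]. They do not involve the ground field. One therefore expects an analogue of Chevalley's existence theorem over $\mathbb Z$. Li [Li] proves this analogue for toroidal embeddings of reductive groups.

**Previous results.** Besides [Li], the best results I know are the following.

- Group compactifications were treated in all characteristics by Strickland [St], and over general bases by Nath [Na].
- For symmetric spaces in characteristic $\ne2$, De Concini–Springer [DS] constructed wonderful compactifications. Bao–Song constructed integral models of affine and canonical embeddings [BS1] and proved $F$-regularity [BS2]. See also Tange [Ta].
- Knop [K3] classified the homogeneous spaces of rank one in all characteristics. Knop–Röhrle [KR] did the same for connected reductive spherical subgroups.
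- For an arbitrary spherical variety, preservation of the invariants (see Sakellaridis [Sa]) and Frobenius splitting (Brion–Inamdar [BI]) were known outside an unspecified finite set of primes.

We treat all spherical varieties and determine the bad primes exactly. In characteristic zero, a spherical root is *of type N* if it lies in $2\mathbb Z\Phi$. These roots are $2\alpha$ with $\alpha\in S$, the root $2(\alpha_1+\dots+\alpha_m)$ with support $B_m$, and the root $4\alpha_1+2\alpha_2$ with support $G_2$.

**Theorem A.** *Let $X$ be a spherical $G$-variety over $\overline{\mathbb Q}$. Put $A=\mathbb Z$ if $X$ has no spherical root of type N, and $A=\mathbb Z[1/2]$ otherwise. There is a flat separated $G_A$-scheme $\mathcal X$ of finite type over $A$, with $\mathcal X_{\overline{\mathbb Q}}\cong X$, such that the following hold for every algebraically closed field $k$ over $A$.*

1. *$\mathcal X_k$ is a spherical variety with the same lattice and valuation cone as $X$. Specialization of divisors is a bijection on colors. It preserves $\rho$, the simple roots moving each color, and the colored fan.*
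2. *If $X$ is affine, projective, complete or smooth, then $\mathcal X$ is respectively affine, projective, proper or smooth over $A$.*
3. *If $X$ is affine, then $k[\mathcal X_k]$ has a good filtration. If $\operatorname{char}k>0$, then $\mathcal X_k$ is strongly $F$-regular, and it is globally $F$-regular when $X$ is projective.*

**Theorem B.** *Suppose $X$ has a spherical root of type N. Over a discrete valuation ring of mixed characteristic $(0,2)$, there is no flat $G$-scheme of finite type whose geometric generic fibre is a base change of $X$ and whose geometric special fibre is spherical with the same lattice and valuation cone.*

**Corollary C.** *Every spherical subgroup of $G_{\overline{\mathbb Q}}$ is conjugate to the geometric generic fibre of a flat subgroup scheme $\mathcal H\subset G_A$ such that all geometric fibres of $G_A/\mathcal H$ are spherical with the same invariants. Every spherical system in Luna's sense is realized by a smooth wonderful variety in every characteristic $\neq2$, and also in characteristic $2$ if it has no root of type N.*

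This is the existence half of Luna's classification in positive characteristic. We make no converse claim, since some spherical varieties in characteristic $p$ do not lift [K2].

**Method.** The invariant valuations that extend the $p$-adic valuation form a polyhedron $\mathcal P$ with recession cone $\mathcal V$. Its tangent cones are the valuation cones of the possible reductions of $X$. For odd $p$, a theorem of Knop shows that $\mathcal P$ has no obtuse dihedral angle. As in Coxeter's theory of such polyhedra, $\mathcal P$ must then be a cone, and its apex gives the model. We then rule out inseparability in the reduction by an argument that reduces to rank one.

The averaging of valuations comes from Luna–Vust theory [K1], and the filtrations from Grosshans [Gr]. Lifting powers of semi-invariants to characteristic zero was used in [KR].

## 2. Conventions and quoted results

Write $X^\circ$ and $X_B$ for the open $G$-orbit and the open $B$-orbit. Let $P$ be the stabilizer of $X_B$, with unipotent radical $U_P$ and set of simple roots $S^p$. We call the elements of $S^p$ *black* and the other simple roots *white*. The lattice $\Lambda$ is orthogonal to $S^p$. We choose $B$-eigenfunctions $f_\lambda$ ($\lambda\in\Lambda$) with $f_\lambda f_\mu=f_{\lambda+\mu}$. We fix a Weyl-invariant scalar product and use Bourbaki's numbering.

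We may assume that $G$ is a product of a torus and a simply connected group, so that line bundles on normal $G$-varieties can be linearized. This is harmless: a finite flat central subgroup that acts trivially on the generic fibre of a flat separated scheme acts trivially.

**(F1) Power reductivity** [FK, Gr]. Over any base ring, if $R\to R'$ is a surjection of $G$-algebras, every $B$-eigenvector of $R'$ has a power that lifts to a $B$-eigenvector of $R$. Over a noetherian base, $R^U$ is finitely generated if $R$ is. Over an algebraically closed field, $R$ is integral over any $G$-subalgebra over which $R^U$ is integral.

**(F2) Embeddings in any characteristic** [K1]. Embeddings of $X^\circ$ correspond to colored fans, and complete embeddings to fans that cover $\mathcal V$. One has $\mathcal V=N$ exactly when the generic stabilizer contains a maximal unipotent subgroup.

For an orbit $Z$ with cone $C_Z$, let $X_Z$ be the complement of the $B$-stable prime divisors not containing $Z$. It is affine, and its regular eigenfunctions are the multiples of the $f_\lambda$ with $\lambda\in C_Z^\vee$. The open set $GX_Z$ is quasi-projective. If $X$ is affine or projective, then $X_Z$ is the non-vanishing locus of a $B$-eigenfunction, respectively of a $B$-eigensection of a power of a given ample bundle.

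If $X$ is affine with weight monoid $\Gamma$, then $S^p=S\cap\Gamma^\perp$. Its colored fan consists of the pairs $(C,\rho^{-1}(C))$, where $C$ is a face of $\Gamma^\vee$ whose relative interior meets $\mathcal V$.

**(F3) Spherical roots in any characteristic.**

(a) In characteristic $\ne2$, distinct spherical roots satisfy $(\sigma,\tau)\le0$ [K3, Theorem 4.5]. In particular they are linearly independent.

(b) Suppose a simple root moves two colors, and $D$ is one of them. Then $\rho(D)(\gamma)\le0$ for every spherical root $\gamma$ not proportional to a simple root [K2, Proposition 6.5].

(c) Each spherical root, with the black and white marking of its support, occurs in rank one and is listed in [K3, §7]. In characteristic $2$ the support has at most two white vertices. If it has two, the root is, up to a scalar, one of the following:

- $\alpha_1+2^a\alpha_2$ with $a\in\mathbb Z$ in $A_1\times A_1$, or $\alpha_1+\alpha_2$ in $G_2$;
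- with $\alpha_1,\alpha_m$ white: $\alpha_1+\dots+\alpha_m$ in $A_m$ or $B_m$, or $2\alpha_1+\dots+2\alpha_{m-1}+\alpha_m$ in $C_m$;
- with $\alpha_1,\alpha_2$ white: $\alpha_1+2\alpha_2+\dots+2\alpha_{m-1}+\alpha_m$ in $C_m$, or $\alpha_1+2\alpha_2+\dots+2\alpha_m$ in $B_m$.

The remaining facts are in characteristic zero. There a simple root $\alpha$ moves two colors $D_\alpha^\pm$ exactly when $\alpha\in\Sigma$. In that case $\rho(D^\pm_\alpha)(\alpha)=1$ and $\rho(D_\alpha^+)+\rho(D_\alpha^-)=\alpha^\vee|_\Lambda$.

**(F4) Losev's theorems** [Lo, Theorems 1 and 2]. The lattice, valuation cone and colors determine $X^\circ$. The group $\operatorname{Aut}^G(X^\circ)$ acts faithfully on the $f_\lambda$. It is the subgroup of $\operatorname{Hom}(\Lambda,\mathbb G_m)$ trivial on the set $\Sigma^\#$ obtained from $\Sigma$ by doubling:

- the roots outside $\mathbb Z\Phi$;
- the simple roots $\alpha$ with $\rho(D_\alpha^+)=\rho(D_\alpha^-)$;
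- the roots $\alpha_1+\dots+\alpha_m$ of type $B_m$, $m\ge2$, with $\alpha_m$ black, and the roots $2\alpha_1+\alpha_2$ of type $G_2$.

**(F5) The associated wonderful variety** [Lu1, Lu2]. Let $\Sigma'$ be obtained by doubling only the roots outside $\mathbb Z\Phi$. Divide $X^\circ$ by the automorphisms trivial on $\Sigma'$. The quotient has lattice $\mathbb Z\Sigma'$, so it has a wonderful completion $X'$.

The complement of the colors in $X'$ is the big cell $\Omega\cong U_P\times\mathbb A^{\Sigma'}$. The coordinates on the second factor are $z_\sigma=f_{-\sigma}$, and their common zero set is the open cell of the closed orbit $G/P^-$.

- For $\sigma\in\Sigma'$, the closure $X'_\sigma$ of $\{z_\tau=0\text{ for }\tau\ne\sigma\}$ is wonderful of rank one, with root $\sigma$ and the same $S^p$.
- For $I\subset S$, let $P_I$ and $L_I$ be the standard parabolic and Levi subgroups. The cell $\Omega$ retracts onto its fixed locus under the connected centre of $L_I$. The closure $X'^I$ of this locus is a wonderful $L_I$-variety, whose spherical roots are those supported in $I$. The retraction is a $P_I$-equivariant rational map $X'\dashrightarrow X'^I$, and it identifies the colors moved by each $\alpha\in I$.

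## 3. The polyhedron of invariant valuations

In this section $K$ is an algebraic closure of a discretely valued field, with a valuation $\operatorname{val}:K^\times\to\mathbb Q$ extending the given one. Let $O$ be its valuation ring, $\mathfrak m$ the maximal ideal and $k$ the residue field. Valuations are $\mathbb Q$-valued and extend $\operatorname{val}$. *Invariant* means invariant under $G(O)$.

**Averaging.** Let $R$ be a $G_K$-domain and $v$ a valuation of its fraction field. For $f\in R$ write $g\cdot f=\sum h_i(g)f_i$, with $h_i\in O[G]$ linearly independent modulo $\mathfrak m$. Then $v(gf)=\min_i v(f_i)$ whenever the reduction of $g\in G(O)$ lies in a suitable dense open set.

Hence $\bar v(f)=\min_i v(f_i)$ defines an invariant valuation. It satisfies $\bar v\le v$ on $R$, and it agrees with $v$ on any $G$-stable subfield on which $v$ is invariant. This has two consequences:

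- Invariant valuations of $G$-stable subfields have invariant extensions.
- For invariant $v$, the subsets $\{v\ge c\}$ and $\{v>c\}$ of $R$ are $G_O$-submodules.

**Proposition 3.1.** *Let $X$ be a spherical variety over $K$.*

1. *An invariant valuation $v$ of $K(X)$ is determined by the point $n\in N$ given by $n(\lambda)=v(f_\lambda)$; write $v=v_n$. These points form a polyhedron $\mathcal P(X)$ with nonempty interior and recession cone $\mathcal V$.*
2. *The residue field of $v_n$ is the function field of a spherical homogeneous space $X_n$ over $k$. Its lattice contains $\Lambda$ with finite index, and it has the same $S^p$ as $X$. Its valuation cone is the tangent cone of $\mathcal P(X)$ at $n$.*

*Proof.* First let $X=\operatorname{Spec}R$, where $R$ is a finitely generated $G_K$-domain, not necessarily normal, with $R^U=\bigoplus_{\lambda\in\Gamma}Kf_\lambda$.

Choose $\lambda_1,\dots,\lambda_l\in\Gamma$ that generate the cone $\mathbb Q_{\ge0}\Gamma$. Let $W_i$ be the Weyl module over $\mathbb Z$ of highest weight $\lambda_i$. Put $\mathcal S=\operatorname{Sym}(\bigoplus W_i)$, graded by $\mathbb N^l$, and write $|d|=\sum d_i\lambda_i$ for $d\in\mathbb N^l$. Let $\varphi:\mathcal S_K\to R$ be the equivariant homomorphism that sends the generator of $W_i$ to $f_{\lambda_i}$.

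For each $B$-eigenvector $s\in\mathcal S$ of degree $d$ and weight $\mu$ with $\varphi(s)=cf_\mu\ne0$, impose the inequality
$$n(|d|-\mu)\le\operatorname{val}(c).\tag{1}$$
Since $\mathcal S^U$ is finitely generated, these inequalities define a polyhedron $\mathcal P$. If $|d|=\mu$, then $c$ is an integer and (1) is automatic. Otherwise $|d|-\mu$ is a nonzero sum of positive roots. So $\mathcal P$ has nonempty interior.

*Necessity.* An invariant valuation is at least $n(\lambda_i)$ on $\varphi(W_i)$. It is therefore at least $n(|d|)$ on $\varphi(s)$, which is (1).

*Uniqueness.* Suppose invariant valuations $v,v'$ agree on all $f_\lambda$ and that $v'(f)>v(f)=0$ for some $f\in R$. Put $J=\{h\in R: v(h)\ge0,\ v'(h)>0\}$. Its image in the residue field of $v$ is a nonzero $G_k$-module, so it contains a $B$-eigenvector. Apply (F1) to the algebra $O\oplus Jt\oplus Jt^2\oplus\cdots$. A power of that eigenvector lifts to some $cf_\lambda\in J$ with $v(cf_\lambda)=0$. This contradicts $v(f_\lambda)=v'(f_\lambda)$.

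*Existence.* Let $n\in\mathcal P$. After rescaling the $f_\lambda$ we may assume $n=0$. Put $\mathcal B=\varphi(\mathcal S_O)$.

If $cf_\mu\in\mathcal B$, then $c\in O$. Indeed, a power of $cf_\mu$ lifts to $\mathcal S_O^U$ by (F1), and (1) gives $\varphi(\mathcal S_O^U)\subset\bigoplus Of_\lambda$. When $\operatorname{char}K=p$, one first uses (F1) for $\mathcal S\to\mathcal S/p$ to extend (1) to the eigenvectors of $\mathcal S/p$.

It follows that $\prod f_{\lambda_i}$ is not nilpotent in $\mathcal B/\mathfrak m\mathcal B$. Choose a prime $\mathfrak p$, minimal over $\mathfrak m\mathcal B$, that does not contain it. By (F1), $R$ is finite over $\mathcal B_K$. The algebra $\mathcal B$ comes by base change from a flat domain of finite type over a discrete valuation ring. Hence $\dim\mathcal B/\mathfrak p=\dim R$.

Choose a valuation ring of $K(X)$ dominating $\mathcal B_{\mathfrak p}$, with valuation $v$. Its residue field has transcendence degree $\dim R$ over $k$. So $v$ is a finite prolongation of a Gauss valuation. It therefore has value group $\mathbb Q$ and a finitely generated residue field.

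We have $0\le\bar v\le v$ on $\mathcal B$. Thus $\bar v(f_{\lambda_i})=0$ for all $i$, and $\bar v=v_0$. Its centre on $\mathcal B$ is again $\mathfrak p$, so its residue field is also finitely generated.

*Trivially valued fields.* Over a trivially valued algebraically closed field, the same inequalities with right side $0$ describe the valuation cone. Necessity is proved as before. For existence, extend scalars to the algebraic closure of a rational function field in $t$, with the $t$-adic valuation, and restrict. In particular, the recession cone of $\mathcal P$ is $\mathcal V$.

*The reduction.* Keep $n=0$ and put $\bar R=\{f\in R:v_0(f)\ge0\}/\{v_0>0\}$. By (F1), every $B$-eigenvector of this domain has a power proportional to some $\bar f_\lambda$. Hence $\bar R$ is multiplicity free, its lattice contains $\Lambda$ with finite index, and it is integral over the image of $\mathcal S_k$. Its fraction field is finitely generated, so $\bar R$ is finitely generated.

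Let $X_0$ be the open orbit in $\operatorname{Spec}\bar R$. It has the same $S^p$ by (F2). Apply the preceding paragraph to $\mathcal S_k\to\bar R$. It shows that $\mathcal V(X_0)$ is defined by those inequalities (1) for which $\operatorname{val}(c)=0$. This is the tangent cone of $\mathcal P$ at $0$.

*General $X$.* We may assume that $X$ is projective. Apply the affine case to a cone over $X$ and the group $G\times\mathbb G_m$. Invariant valuations of $K(X)$ extend to the cone. The inequalities (1) involve only weights of degree zero, and two invariant valuations of the cone that agree on these weights differ by a multiple of the degree. The assertions follow by passing to degree zero. ∎

We record two consequences.

**(3.2)** A dominant equivariant rational map $X\dashrightarrow Y$ induces a surjection $\mathcal P(X)\to\mathcal P(Y)$. This follows from averaging.

**(3.3)** Let $\eta\in\mathcal V$ and suppose that $\operatorname{gr}_\eta R$ is finitely generated with weight monoid $\Gamma$. The inequalities (1) for $\operatorname{gr}_\eta R$ are exactly those for $R$ with $\eta(|d|-\mu)=0$. Indeed, $\varphi(s)$ survives in degree $\eta(|d|)$ exactly in that case. In particular, the valuation cone of $\operatorname{gr}_\eta R$ is $\mathcal V+\mathbb Q\eta$.

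The facet normals of $\mathcal P(X)$ generate $\mathbb Q_{\ge0}\Sigma$. So each spherical root $\sigma$ is the normal of a facet. This facet lies in the hyperplane $n(\sigma)=c_\sigma(X)$, where $c_\sigma(X)=\max_{n\in\mathcal P(X)}n(\sigma)$.

**Lemma 3.4.** *If $\operatorname{char}K=0$ and $\sigma\in\Sigma'$, then $c_\sigma(X)=c_\sigma(X'_\sigma)$, where $X'_\sigma$ is given the restriction of $z_\sigma$.*

*Proof.* By (3.2), $c_\sigma(X)=c_\sigma(X')$. Let $R$ be the section ring of an ample bundle on $X'$, and let $\eta$ be the order of vanishing along $X'_\sigma$. Then $\eta(\sigma)=0$, and $\eta(\tau)=-1$ for the other $\tau\in\Sigma'$.

By (3.3), passing to $\operatorname{gr}_\eta R$ retains exactly the inequalities with normal proportional to $\sigma$. So it does not change $c_\sigma$. The part of $\operatorname{gr}_\eta R$ of $\eta$-degree zero is a homogeneous coordinate ring of $X'_\sigma$. Apply (3.2) again. ∎

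## 4. Rank one and the choice of a rational form

By Akhiezer's classification [Ak], [Wa, Table 1], we have $X'_\sigma\cong G\times^{P_J^-}Y$. Here $J=S^p\cup\operatorname{supp}\sigma$, and $Y=X'^J$ is a variety for the adjoint group with simple roots $\operatorname{supp}\sigma$. If $\sigma$ is not of type N, then $Y$ is in the following table. The last column gives the generic stabilizer up to isogeny.

| Support | $\sigma$ | White vertices | $Y$ | Stabilizer |
|---|---|---|---|---|
| $A_m$, $m\ge1$ | $\alpha_1+\dots+\alpha_m$ | $\alpha_1,\alpha_m$ | $\mathbb P^m\times\mathbb P^{m\vee}$ | $GL_m$ |
| $B_m$, $m\ge2$ | $\alpha_1+\dots+\alpha_m$ | $\alpha_1$ | quadric $Q^{2m}$ | $SO_{2m}$ |
| $B_m$, $m\ge2$ | $\alpha_1+\dots+\alpha_m$ | $\alpha_1,\alpha_m$ | $SO_{2m+2}/P_{1,m+1}$ | $GL_m\ltimes\bigwedge^2$ |
| $B_3$ | $\alpha_1+2\alpha_2+3\alpha_3$ | $\alpha_3$ | $\mathbb P^7$ | $G_2$ |
| $C_m$, $m\ge3$ | $\varepsilon_1+\varepsilon_2$ | $\alpha_2$ | $\mathrm{Gr}(2,2m)$ | $Sp_2\times Sp_{2m-2}$ |
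| $C_m$, $m\ge3$ | $\varepsilon_1+\varepsilon_2$ | $\alpha_1,\alpha_2$ | $\mathrm{Fl}(1,2;2m)$ | $B_{Sp_2}\times Sp_{2m-2}$ |
| $D_m$, $m\ge2$ | $2\varepsilon_1$ | $\alpha_1$ (both if $m=2$) | $\mathbb P^{2m-1}$ | $SO_{2m-1}$ |
| $F_4$ | $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ | $\alpha_4$ | Cayley plane | $Spin_9$ |
| $G_2$ | $2\alpha_1+\alpha_2$ | $\alpha_1$ | $Q^6$ | $SL_3$ |
| $G_2$ | $\alpha_1+\alpha_2$ | both | a $\mathbb P^2$-bundle over $Q^5$ | $GL_2\ltimes U'$, $\dim U'=3$ |

The third variety is a component of the variety of isotropic flags of dimensions $1$ and $m+1$. The last one parametrizes pairs $(\ell,\Pi)$, where $\ell$ is a null line in the trace-zero octonions and $\Pi$ is a plane in its three-dimensional annihilator. The group $U'$ is unipotent.

For type N, $Y$ is $\mathbb P^{2m}$ ($m\ge1$) or $\mathbb P^6$. It is the quotient of $Q^{2m}$ or $Q^6$ by an involution, where $Q^2=\mathbb P^1\times\mathbb P^1$.

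These classical constructions, made with split forms, give smooth projective schemes $\mathcal Y$ with geometrically integral fibres. They are defined over $\mathbb Z$, or over $\mathbb Z[1/2]$ in type N. Each contains the flag scheme of its closed orbit as a closed subscheme, given by the usual incidence, isotropy or hyperplane condition.

The reduced generic stabilizers have the same description in every allowed characteristic; see also [K3, §7]. None contains a maximal unipotent subgroup. So the valuation cone of each geometric fibre is a half-line. The same holds for $\mathcal X_\sigma=G\times^{P_J^-}\mathcal Y$, by [K3, Lemma 2.1].

Fix a $B$-eigenfunction $z$ of weight $-\sigma$ on $\mathcal X_\sigma$ that is a unit at the generic point of every fibre. We call it the *standard coordinate*. For an allowed prime $p$, the fibre over $p$ defines an invariant valuation with value $0$ on $z$. By Proposition 3.1(2), this valuation is the endpoint of the half-line $\mathcal P$. Thus
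$$c_\sigma(\mathcal X_{\sigma,K})=0.\tag{2}$$

A *standard form* of $X$ is a $G_{\mathbb Q}$-form together with eigenfunctions $f_\lambda$ defined over $\mathbb Q$, such that $(X'_\sigma,z_\sigma)\cong(\mathcal X_{\sigma,\mathbb Q},z)$ over $\mathbb Q$ for every $\sigma\in\Sigma'$.

**Proposition 4.1.** *Every spherical variety over $\overline{\mathbb Q}$ has a standard form. For a standard form, all embeddings of $X^\circ$ and all their $B$-stable prime divisors are defined over $\mathbb Q$.*

*Proof.* Choose isomorphisms $X'_\sigma\cong\mathcal X_{\sigma,\overline{\mathbb Q}}$. Choose the $f_\lambda$ so that each $z_\sigma$ restricts to the standard coordinate.

Let $g\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Since $G$ is split, the conjugate of $X^\circ$ by $g$ has the same invariants. By (F4) there is a $g$-semilinear equivariant automorphism $\iota_g$ of $X^\circ$. Write $\iota_g(f_\lambda)=t(\lambda)f_\lambda$, where $t$ is a character of $\Lambda$.

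On $X'_\sigma$, the map induced by $\iota_g$ differs from the standard Galois action by an equivariant automorphism. By (F4) for $X'_\sigma$, we have $t(\sigma)=\pm1$. The sign is $+$ unless $\sigma$ is simple or belongs to the third item of (F4).

Suppose $\sigma=\alpha$ is simple and $\rho(D_\alpha^+)\ne\rho(D_\alpha^-)$. Then $\iota_g$ preserves both colors, and hence both rulings of $X'^{\{\alpha\}}=\mathbb P^1\times\mathbb P^1$. So again $t(\alpha)=1$.

Thus $t$ is trivial on $\Sigma^\#$. By (F4) we can modify $\iota_g$ uniquely so that it fixes every $f_\lambda$. By uniqueness the $\iota_g$ form a continuous descent datum, which is effective because $X^\circ$ is quasi-projective. It induces the standard action on each $X'_\sigma$, because it fixes $z_\sigma$.

For any standard form, the colors $D_\alpha^\pm$ are Galois stable because the rulings are. Every other color is the only color moved by some simple root, so it is stable too. Hence every colored fan is stable. Each embedding then descends, being covered by stable quasi-projective open sets. Its $G$-stable divisors are determined by their valuations, so they are also stable. ∎

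From now on $X$ has a standard form, and $F=\mathbb Q(X)$.

We will use rings $\bigoplus_dH^0(X,\sum d_i\delta_i)t^d\subset F[t_1^{\pm1},\dots,t_b^{\pm1}]$, where the $\delta_i$ are $B$-stable Cartier divisors. The cases needed are ample section rings and Cox rings. They define spherical varieties for $G\times\mathbb G_m^b$ with the same $\Sigma$ and the same $X'$. The functions $f_\lambda t^d$ make them standard forms.

## 5. The polyhedron is a cone

Let $p$ be a prime that is not invertible in $A$. Take $K=\overline{\mathbb Q}$ with an extension of the $p$-adic valuation.

**Theorem 5.1.** $\mathcal P(X)=\mathcal V$.

*Proof.* By Lemma 3.4 and (2), the facet $\mathcal P_\sigma$ with normal $\sigma\in\Sigma$ lies in the hyperplane $n(\sigma)=0$. We must show that there are no other facets. By Proposition 3.1, if two facets meet at $n$, their normals are positive multiples of spherical roots of $X_n$.

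**The case $p\ne2$.** Identify $N$ with $\Lambda_{\mathbb Q}$ by the scalar product, and fix $\sigma\in\Sigma$. The facet $\mathcal P_\sigma$ is cut out of its hyperplane by the inequalities of the facets that meet it. By (F3a), their normals have nonpositive scalar product with $\sigma$. So for any $n\in\mathcal P(X)$, the orthogonal projection $n+s\sigma$ ($s\ge0$) onto that hyperplane lies in $\mathcal P_\sigma$.

Take $n$ in the relative interior of any other facet, with normal $\gamma$. Then $s>0$, and $n+s\sigma\in\mathcal P(X)$ forces $(\sigma,\gamma)\le0$.

If $\gamma$ were proportional to no element of $\Sigma$, this would hold for every $\sigma\in\Sigma$. Since $\gamma\in\mathbb Q_{\ge0}\Sigma$, we would get $(\gamma,\gamma)\le0$, which is impossible.

**The case $p=2$.** Now $\Sigma$ has no root of type N.

*Step 1.* Let $\alpha\in\Sigma\cap S$. Let $\gamma$ be the normal of a facet that meets $\mathcal P_\alpha$, and suppose $\gamma$ is not proportional to a simple root. We claim that
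$$\rho(D_\alpha^\pm)(\gamma)\le0,\quad\text{and hence}\quad(\alpha,\gamma)\le0.\tag{3}$$

Let $n$ lie on both facets. Let $y_\pm$ be the affine coordinates on $X'^{\{\alpha\}}=\mathbb P^1\times\mathbb P^1$, on which the negative root subgroup acts by $u_{-\alpha}(s)y=y/(1+sy)$. Comparing zeros and poles in $s$ gives
$$f_\lambda(u_{-\alpha}(s)x)=f_\lambda(x)\prod_\pm\bigl(1+sy_\pm(x)\bigr)^{\rho(D_\alpha^\pm)(\lambda)}.$$

Since $n(\alpha)=0$, the uniqueness in Proposition 3.1 shows that $v_n$ restricts to the Gauss valuation of $K(y_+,y_-)$. So $X_n$ maps dominantly and $P_\alpha$-equivariantly to $\mathbb P^1\times\mathbb P^1$, and the displayed identity holds on $X_n$. Therefore $\alpha$ moves two colors of $X_n$, and their functionals are positive multiples of $\rho(D_\alpha^\pm)$. Now (F3b) gives (3).

*Step 2.* Suppose a facet normal $\gamma$ is proportional to no element of $\Sigma$. Write it as a positive combination of elements of $\Sigma$. These are linearly independent, supported in $\operatorname{supp}\gamma$, and orthogonal to $S^p$. Their number is thus at most the number of white vertices of $\operatorname{supp}\gamma$. So there are exactly two of them, $\sigma$ and $\tau$, and $\gamma$ is in the list (F3c).

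We claim that, up to scaling $\gamma$, one of the following holds:

1. $\sigma$ and $\tau$ are simple;
2. the support is $B_2$, with $\{\sigma,\tau\}=\{\alpha_2,\alpha_1+\alpha_2\}$ and $\gamma=\alpha_1+2\alpha_2$;
3. the support is $B_m$ with $m\ge3$, and $\sigma=\alpha_1$, $\tau=\alpha_2+\dots+\alpha_m$, $\gamma=\sigma+2\tau$.

If the support has two vertices, then $\sigma$ and $\tau$ are proportional to two of $\alpha_1,\alpha_2,\alpha_1+\alpha_2$. The list and the inequality $(\sigma,\tau)\le0$ leave cases 1 and 2.

Suppose the support has $m\ge3$ vertices. Its marking then determines the root up to a scalar, in both (F3c) and the table of §4. So neither $\sigma$ nor $\tau$ has full support. A support contains every black neighbour of each of its vertices, because the root is orthogonal to $S^p$. Hence $\sigma$ and $\tau$ each involve exactly one of the two white vertices.

If $\alpha_1,\alpha_m$ are white, one of the two supports is $A_{m-1}$ with a single white vertex at its end. This does not occur in §4. If $\alpha_1,\alpha_2$ are white, one root is $\alpha_1$. The other is supported on $\alpha_2,\dots,\alpha_m$ with only $\alpha_2$ white. By §4 this forces case 3.

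*Step 3.* Order the facets with normals in $\mathbb Q_{\ge0}\sigma+\mathbb Q_{\ge0}\tau$ by angle. Consecutive ones meet. To see this, translate far in a direction of $\mathcal V$ on which $\sigma,\tau$ vanish and all other spherical roots are negative; there all other inequalities are strict.

In case 1, (3) shows that the first and the last of the successive angles are each at least $\pi/2$. This is impossible, because the angle between $\sigma$ and $\tau$ is less than $\pi$.

In cases 2 and 3, $\gamma$ is the only possible intermediate normal, so (3) applies to it. In case 2 we have $(\alpha_2,\gamma)>0$, a contradiction. In case 3, the integers $\rho(D_{\alpha_1}^\pm)(\tau)$ have sum $-1$, so one of them is nonnegative. The corresponding color has value at least $1$ on $\gamma=\alpha_1+2\tau$. This again contradicts (3). ∎

We write $w_p$ for the restriction to $F$ of the valuation $v_0$. Thus $w_p(f_\lambda)=0$ for all $\lambda$.

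## 6. Integral coordinate rings

In this section $X$ is affine. Write $R=\mathbb Q[X]=\bigoplus_{\lambda\in\Gamma}R_\lambda$, with $R_\lambda$ irreducible of highest weight $\lambda$. By normality, $\Gamma$ is saturated in $\Lambda$. Define
$$\mathcal R=\{h\in R: w_p(h)\ge0\text{ for all primes }p\text{ not invertible in }A\}.$$

Write $\mu\preceq\lambda$ if $\lambda-\mu\in\mathbb Q_{\ge0}\Sigma$, and put $R_{\preceq\lambda}=\bigoplus_{\mu\preceq\lambda}R_\mu$. For $\eta\in\mathcal V$, the value $\eta(h)$ is the minimum of $\eta(\mu)$ over the nonzero components $h_\mu$ of $h$. Hence $h\in R_{\preceq\lambda}$ if and only if $\eta(h)\ge\eta(\lambda)$ for all $\eta\in\mathcal V$. In particular $R_{\preceq\lambda}R_{\preceq\mu}\subset R_{\preceq\lambda+\mu}$.

Write $\mathbb Z[G/U^-]=\bigoplus H^0(\lambda)_{\mathbb Z}$, with its canonical highest weight vectors $e_\lambda$. Filter $R$ by the height $\operatorname{ht}\lambda=\sum_{\beta>0}\langle\lambda,\beta^\vee\rangle$. Sending $f_\lambda$ to $e_\lambda$ identifies $\operatorname{gr}R$ with $\bigoplus_{\lambda\in\Gamma}H^0(\lambda)_{\mathbb Q}$. We regard the quotients $s/e_\lambda$, for $s\in H^0(\lambda)$, as functions on the open cell $U_P\subset G/P^-$. Let $x_\beta$ be the root coordinates on $U_P$.

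**Theorem 6.1.** *We have $\operatorname{gr}\mathcal R=\bigoplus_{\lambda\in\Gamma}H^0(\lambda)_A$, and each element of $H^0(\lambda)_A$ lifts to $\mathcal R\cap R_{\preceq\lambda}$. Moreover there are algebraically independent lifts $\tilde x_\beta$ of the $x_\beta$ such that*
$$\mathcal R[f_\lambda^{-1}:\lambda\in\Gamma]=A[\tilde x_\beta]\otimes A[\Lambda],\tag{4}$$
*and for every $\eta\in\mathcal V$,*
$$\eta\Bigl(\sum c_{a,\nu}\tilde x^af_\nu\Bigr)=\min\{\eta(\nu):c_{a,\nu}\ne0\}.\tag{5}$$

*Proof.* The $G_{\mathbb Z}$-module generated by the $f_\lambda$, $\lambda\in\Gamma$, lies in $\mathcal R$ and spans $R$. Hence $\mathcal R\otimes\mathbb Z_{(p)}=\{h\in R:w_p(h)\ge0\}$. We first work over $O=\mathbb Z_{(p)}$ and write $\mathcal R$ for this localization. Put $k=\overline{\mathbb F}_p$. Let $M_\lambda$ be the projection of $\mathcal R_{\preceq\lambda}=\mathcal R\cap R_{\preceq\lambda}$ to $R_\lambda=H^0(\lambda)_{\mathbb Q}$.

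*Step 1: an upper bound.* In the part of $\mathcal R$ of height at most $\operatorname{ht}\lambda$, the weight space of weight $\lambda$ is $Of_\lambda$. By Frobenius reciprocity, a $G_O$-submodule of $H^0(\lambda)_{\mathbb Q}$ with highest weight space $Oe_\lambda$ lies in $H^0(\lambda)_O$. Thus
$$\bigoplus M_\lambda\subset\operatorname{gr}\mathcal R\subset\bigoplus H^0(\lambda)_O.$$
So $E=\bigcup_\lambda M_\lambda/e_\lambda$ is a $T$-stable subalgebra of $O[U_P]$.

*Step 2: $x_\beta\in E$ if $\beta$ is supported in a set $I=S^p\cup\{\alpha\}$.*

Let $h\in\mathbb Q[\Omega]$. Then $\eta(h)\ge0$ for all $\eta\in\mathcal V$, so $hf_\lambda\in R_{\preceq\lambda}$ for a suitable $\lambda$. Take the $\lambda$-component and divide it by $e_\lambda$. This defines a $B$-equivariant homomorphism $\mathbb Q[\Omega]\to\mathbb Q[U_P]$ that kills every $z_\sigma$. It is restriction to the closed orbit, because the only $B$-equivariant endomorphism of the cell $U_P$ is the identity. So it suffices to find $h\in\mathbb Q[\Omega]$ that restricts to $x_\beta$ and has $w_p(h)\ge0$.

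The space $\mathbb QI\cap(S^p)^\perp$ is a line, so $X'^I$ has rank at most one. It is therefore the generic fibre of a scheme $\mathcal Y$ over $O$ that is either a flag scheme or one of the schemes of §4. By uniqueness in Proposition 3.1, $w_p$ restricts on $\mathbb Q(X'^I)$ to the valuation of the special fibre of $\mathcal Y$.

Take a high power of a linearized ample bundle on $\mathcal Y$. Its sections surject onto those on the closed flag subscheme. On that subscheme $x_\beta=\bar s/\bar s_0$, where $\bar s_0$ is the highest weight section. Lift these to $T$-eigensections $s$ and $s_0$. The kernel of restriction has only lower weights, so $s_0$ is a $B$-eigensection. It has no zero on the big cell of $X'^I$, and it is nonzero modulo $p$. The pullback of $s/s_0$ is the required $h$.

*Step 3: $E=O[U_P]$.* Let $\mathfrak k\subset\mathfrak g_k/\mathfrak p_k^-$ be the common kernel of the differentials at the origin of the elements of $E$. The image of $M_\lambda$ in $H^0(\lambda)_k$ defines an equivariant morphism from $(G/P^-)_k$ to a projective space. The space $\mathfrak k$ is the common kernel of the differentials of these morphisms, so it is $B^-$-stable.

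If $\mathfrak k\ne0$, it contains a root vector $\xi_\beta$ that is fixed by $U^-$ modulo $\mathfrak p^-$. We claim that $\beta$ is supported in some $S^p\cup\{\alpha\}$. This is clear if $\beta$ is simple. Otherwise choose $\alpha\in S$ with $(\beta,\alpha)>0$.

- Suppose $\beta+\alpha$ is not a root. Then $u_{-\alpha}(t)\xi_\beta=\xi_\beta\pm t\xi_{\beta-\alpha}+\cdots$. So $\beta-\alpha$ is supported in $S^p$.
- Suppose $\beta+\alpha$ is a root. Comparing lengths shows that we are in $G_2$, with $\alpha=\alpha_1$ and $\beta=2\alpha_1+\alpha_2$. Then $u_{-\alpha}(t)\xi_\beta=\xi_\beta\pm2t\xi_{\alpha_1+\alpha_2}\pm3t^2\xi_{\alpha_2}$. Since $2$ and $3$ do not both vanish in $k$, we get $\alpha_2\in S^p$.

This proves the claim. But then $x_\beta\in E$ by Step 2, which contradicts $\xi_\beta\in\mathfrak k$. So $\mathfrak k=0$. Both algebras are positively graded by $T$-weights, and Nakayama's lemma gives $E=O[U_P]$.

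*Step 4: the open $B$-orbit.* By Step 3 we can choose $T$-eigenfunctions $\tilde x_\beta\in\mathcal R_{\preceq\lambda}/f_\lambda$, for a suitable $\lambda$, that lift the $x_\beta$. Put $\mathcal R'=\mathcal R[f_\lambda^{-1}:\lambda\in\Gamma]$. By Step 1, the initial forms of the monomials $\tilde x^af_\nu$ are a basis of $\operatorname{gr}\mathcal R'=O[U_P]\otimes O[\Lambda]$. On each $T$-weight space the filtration is bounded below. So these monomials are a basis of $\mathcal R'$, which is (4) over $O$.

To prove (5), multiply by some $f_\lambda$ so that each monomial $\tilde x^af_\nu$ in the sum lies in $R_{\preceq\nu}$. If $\nu$ is maximal among the exponents that occur, the $\nu$-component of the sum is $\sum_ac_{a,\nu}x^ae_\nu\neq0$. This gives (5).

The $U$-invariants of $\operatorname{gr}\mathcal R'_k$ are spanned by the $e_\mu$. So the $B$-eigenvectors of $\mathcal R'_k$ are the multiples of the $f_\mu$. The map $\mathcal R_k\to\mathcal R'_k$ is injective, because $w_p(f_\lambda)=0$. If $f_\mu\in\mathcal R_k$, then a positive multiple of $\mu$ lies in $\Gamma$ by (F1), and so $\mu\in\Gamma$.

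*Step 5: $M_\lambda=H^0(\lambda)_O$.* We use induction on $\operatorname{ht}\lambda$. By Step 1 we have an exact sequence of finite free $O$-modules
$$0\to\mathcal R_{\prec\lambda}\to\mathcal R_{\preceq\lambda}\to M_\lambda\to0.$$
By induction and Step 1, the first term has a good filtration. So $\operatorname{Ext}^1$ from any Weyl module to $\mathcal R_{\prec\lambda}\otimes k$ vanishes [Ja, II.4.13].

Every $B$-eigenvector of $M_\lambda\otimes k$ therefore lifts to a $B$-eigenvector of $\mathcal R_{\preceq\lambda}\otimes k\subset\mathcal R_k$. By Step 4 the lift is a multiple of some $f_\mu$ with $\mu\in\Gamma$. By (5), elements of $\mathcal R_{\preceq\lambda}$ involve only monomials with $\nu\preceq\lambda$, so $\mu\preceq\lambda$. If $\mu\ne\lambda$, then $f_\mu$ maps to zero in $M_\lambda$. Hence $\mu=\lambda$.

So the kernel of $M_\lambda\otimes k\to H^0(\lambda)_k$ has no $B$-eigenvector, and is zero. The dimensions agree, and Nakayama's lemma gives $M_\lambda=H^0(\lambda)_O$.

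This holds for every $p$, which proves the first assertion over $A$. We can therefore choose the $\tilde x_\beta$ over $A$, and the argument of Step 4 gives (4) and (5) over $A$. ∎

**Corollary 6.2.** *The algebra $\mathcal R$ is finitely generated and free over $A$. Each $\mathcal R_k$ is a normal domain with a good filtration and weight monoid $\Gamma$. It is strongly $F$-regular if $\operatorname{char}k>0$.*

*Proof.* The algebra $\operatorname{gr}\mathcal R$ is the ring of invariants of a torus acting on $A[G/U^-]\otimes A[\Gamma]$. So it is finitely generated, and hence so is $\mathcal R$. Theorem 6.1 also gives freeness, the good filtration, the weight monoid, and the fact that $\mathcal R_k$ is a domain.

Let $\operatorname{char}k=p$. The ring $k[G/U^-]$ is strongly $F$-regular [Ha]. Since $\Gamma$ is saturated, $\operatorname{gr}\mathcal R_k$ is a direct summand of a localized polynomial ring over it. So $\operatorname{gr}\mathcal R_k$ is strongly $F$-regular, and in particular $F$-rational.

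$F$-rationality is open and deforms from a Cartier divisor; see [HH, Ve]. The non-$F$-rational locus of the nonnegatively graded Rees algebra of $\mathcal R_k$ is therefore closed, $\mathbb G_m$-stable, and disjoint from the zero fibre. So it is empty. Hence $\mathcal R_k$ is $F$-rational, normal and Cohen–Macaulay.

Suppose first that $R$ is factorial. Then $\mathcal R\otimes\mathbb Z_{(p)}$ is factorial by Nagata's criterion, since $p$ is a prime element. It is also Cohen–Macaulay, so it is Gorenstein by Murthy's theorem. Thus $\mathcal R_k$ is Gorenstein and $F$-rational, and hence strongly $F$-regular [HH].

In general, choose a smooth projective completion of an equivariant resolution of $X$, with divisorial complement. In its Cox ring, invert the canonical section of this complement. The result $\tilde R$ is a factorial spherical algebra with a standard form, and its part of degree zero is $R$. By uniqueness, its valuations $w_p$ restrict to those of $R$. So $\mathcal R_k$ is a direct summand of $\tilde{\mathcal R}_k$, and is strongly $F$-regular. ∎

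## 7. Proof of Theorem A

It suffices to check the assertions about fibres for $k=\overline{\mathbb F}_p$.

### 7.1. Affine and projective varieties

If $X$ is affine, put $\mathcal X=\operatorname{Spec}\mathcal R$. If $X$ is projective, apply §6 to the section ring of a sufficiently divisible ample $B$-stable divisor, and put $\mathcal X=\operatorname{Proj}\mathcal R$.

By Corollary 6.2, the fibres are spherical with lattice $\Lambda$ and satisfy part 3 of Theorem A. The fibre over $p$ defines the valuation $v_0$. By Proposition 3.1(2) and Theorem 5.1, its valuation cone is $\mathcal V$.

For an orbit $Z$ put
$$\mathcal X_Z=\operatorname{Spec}\{h\in\mathbb Q[X_Z]:w_p(h)\ge0\text{ for all }p\}.$$
By (F2), $X_Z$ is the non-vanishing locus of some $f_\lambda$ or $f_\lambda t^d$. All $w_p$ vanish on this element. So $\mathcal X_Z$ is its non-vanishing locus in $\mathcal X$.

### 7.2. Colors

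The open orbit of $\mathcal X_k$ depends only on $w_p$. To compare colors, we may therefore assume that $X$ is smooth, projective and toroidal.

Let $Z$ be a closed orbit. Formulas (4) and (5), applied to the cone over $X$ in degree zero, give
$$\mathcal X_Z=\operatorname{Spec}\bigl(A[\tilde x_\beta]\otimes A[C_Z^\vee\cap\Lambda]\bigr).$$
This is an affine space over $A$. The closures of the boundary divisors through $Z$ are the coordinate hyperplanes of the second factor. In each fibre their complement is a single $B$-orbit, since all its $B$-eigenfunctions are units.

So $\mathcal X_k$ has an orbit with colored cone $(C_Z,\varnothing)$. These cones cover $\mathcal V(\mathcal X_k)=\mathcal V$. By (F2), the translates of the charts form a complete open subset, which must be all of $\mathcal X_k$. Thus $\mathcal X$ is smooth and $\mathcal X_k$ is toroidal with the same fan. In particular, the boundary divisors specialize bijectively.

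Let $\mathcal D$ and $\mathcal D_k$ be the sets of $B$-stable prime divisors of $X$ and $\mathcal X_k$. The Picard groups are $\mathbb Z^{\mathcal D}/\Lambda$ and $\mathbb Z^{\mathcal D_k}/\Lambda$. Global $F$-regularity gives $H^1(\mathcal X_k,\mathcal O)=H^2(\mathcal X_k,\mathcal O)=0$ [Sm]. So line bundles lift uniquely to $\mathcal X\otimes W(k)$, and specialization is an isomorphism of Picard groups. It also preserves the divisors of the $f_\lambda$. Hence specialization $\mathbb Z^{\mathcal D}\to\mathbb Z^{\mathcal D_k}$ is an isomorphism.

The closure of a color misses all the charts $\mathcal X_Z$. So a color specializes to a nonnegative combination of colors, and specialization restricts to an isomorphism between the groups generated by the colors.

Let $D'$ be a color of $\mathcal X_k$, and let $\sum a_DD$ be its preimage. The translates of $D'$ have no common point, so $D'$ is nef. Nefness passes to the generic fibre, where nef divisors are globally generated [Br]. So $\sum a_DD$ has a $B$-eigensection $f_\lambda$ that does not vanish on a given closed orbit $Z$. This forces $\lambda$ to vanish on $C_Z$. Hence $\lambda=0$ and all $a_D\ge0$.

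A nonnegative integer matrix with a nonnegative integer inverse is a permutation matrix. So specialization is a bijection on colors. It preserves $\rho$, because it preserves the divisors of the $f_\lambda$.

Finally, choose an $A$-point $x$ of $\operatorname{Spec}(A[\tilde x_\beta]\otimes A[\Lambda])\subset\mathcal X$. Pull back the closure of a color $D$ along $P_\alpha\to\mathcal X$, $g\mapsto gx$. This gives a relative divisor on $B\backslash P_\alpha=\mathbb P^1_A$, whose degree is constant. On each fibre the degree is positive exactly when $\alpha$ moves the color. So the simple roots moving each color are preserved.

Now let $X$ be any affine or projective spherical variety. Its fibres have the same lattice, valuation cone and colors. The same holds for the affine cone in the projective case, and the weight monoids agree. By (F2), the colored fan is preserved.

### 7.3. Arbitrary embeddings

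For an orbit $Z$ of $X$, embed $GX_Z$ as an open subset of a projective spherical variety. In the model of that variety, let $\mathcal X(Z)$ be the open subscheme $G\cdot\mathcal X_Z$. By §7.2, its fibres are the simple embeddings with the colored cone of $Z$.

The scheme $\mathcal X(Z)$ does not depend on the choice of completion. Indeed, the equivariant birational map between two choices is an isomorphism on $\mathcal X_Z$, and its domain of definition is $G$-stable.

If $Z\subset\overline{Z''}$, then $\mathcal X(Z'')$ is open in $\mathcal X(Z)$. Glue $\mathcal X(Z)$ and $\mathcal X(Z')$ along the union $\mathcal U$ of those $\mathcal X(Z'')$ for which $\overline{Z''}$ contains both $Z$ and $Z'$. The cocycle condition is an equality of open sets, and it holds on every fibre. We obtain a flat $G_A$-scheme $\mathcal X$ of finite type, whose fibres have the colored fan of $X$. For affine or projective $X$ it is the scheme of §7.1.

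We show that $\mathcal X$ is separated. Let $\mathcal T$ be the closure of the diagonal copy of $\mathcal U$ in $\mathcal X(Z)\times_A\mathcal X(Z')$. Suppose that $\mathcal T\setminus\mathcal U$ is nonempty. It is $G$-stable, and it misses the generic fibre because $X$ is separated.

Blow it up and normalize. A component of the exceptional divisor gives a $G$-invariant valuation $w$ of $F$, centred in $\mathcal T\setminus\mathcal U$. After scaling, $w$ extends the $p$-adic valuation for some $p$. Extend $w$ to $\overline{\mathbb Q}(X)$ and average. Theorem 5.1 then shows that $n=(w(f_\lambda))_\lambda$ lies in $\mathcal V$.

The centres of $w$ on $\mathcal X(Z)$ and $\mathcal X(Z')$ are $G$-stable, so their generic points lie in $\mathcal X_Z$ and $\mathcal X_{Z'}$. Hence $n\in C_Z\cap C_{Z'}\cap\mathcal V$. By the axioms of a colored fan, $n$ lies in the relative interior of a common colored face $C_{Z''}$.

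The chart $\mathcal X_{Z''}$ is obtained from $\mathcal X_Z$ by inverting some $f_\lambda$ with $n(\lambda)=0$. So the centre of $w$ on $\mathcal X(Z)$ lies in $\mathcal U$. Over $\mathcal U$, the scheme $\mathcal T$ is just the diagonal. This is a contradiction.

If $X$ is complete, then all fibres of $\mathcal X$ are complete by (F2). They are geometrically connected, so $\mathcal X$ is proper by [EGA, 15.7.11].

### 7.4. Smoothness

By passing to cones, it suffices to prove the following. In the setting of §6, let $Z$ be an orbit of codimension $c$ in the smooth locus of $X$. Then $\mathcal X_k$ is smooth along the corresponding orbit $Z_k$.

Let $\eta\in\mathcal V$ be the order of vanishing along $Z$. Put $\mathcal I_j=\{h\in\mathcal R:\eta(h)\ge j\}$ and $\mathcal G=\bigoplus\mathcal I_j/\mathcal I_{j+1}$.

By Theorem 6.1, $\mathcal R$ has a basis that consists of lifts to $R_{\preceq\lambda}$ of bases of the $H^0(\lambda)_A$. The ideal $\mathcal I_j$ is spanned by the basis elements with $\eta(\lambda)\ge j$. So $\mathcal G$ is free over $A$ and has the same height-graded ring as $\mathcal R$.

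In particular, $\mathcal G_k$ is a finitely generated domain with weight monoid $\Gamma$. It is the graded ring of $\mathcal R_k$ for the invariant valuation $\eta$, and $\mathfrak p=\mathcal I_{1,k}$ is the ideal of $\overline{Z_k}$. By (3.3), both $\mathcal G_k$ and $\mathcal G_{\overline{\mathbb Q}}$ have valuation cone $\mathcal V+\mathbb Q\eta$.

Let $\kappa$ be the fraction field of $\mathcal G_{0,k}$, and let $\mathcal E=\mathcal G_k\otimes_{\mathcal G_{0,k}}\kappa$. The localization of $\mathcal G_0$ at the prime $(p)$ is a discrete valuation ring, over which each $\mathcal G_j$ becomes free. Since $X$ is smooth along $Z$, it follows that $\mathcal E$ has the Hilbert function of a polynomial ring in $c$ variables.

We claim that $\mathcal E$ is finite over $\kappa[\mathcal E_1]$. Otherwise the ideal generated by $\mathcal G_{1,k}$ has a minimal prime that meets $\mathcal G_{0,k}$ trivially and does not contain all elements of positive degree. This prime is $G$-stable, so it is the centre of an invariant valuation $\zeta$. Then:

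- $\zeta(\lambda)=0$ for all $\lambda\in\Gamma$ with $\eta(\lambda)=0$;
- $\zeta(\lambda)>0$ for all $\lambda\in\Gamma$ with $\eta(\lambda)=1$;
- $\zeta(\lambda_0)=0$ for some $\lambda_0\in\Gamma$ with $\eta(\lambda_0)>0$, by (F1).

The same point $\zeta\in\mathcal V+\mathbb Q\eta$ defines a valuation of $\mathcal G_{\mathbb Q}$. It vanishes on the nonzero elements of degree $0$ and is positive in degree $1$. But $\mathcal G_{\mathbb Q}$ is generated in degree $1$ over the fraction field of its part of degree $0$. Hence $\zeta(\lambda_0)>0$, a contradiction. This proves the claim.

So the $c$ generators of $\kappa[\mathcal E_1]$ are algebraically independent. Comparing Hilbert functions gives $\mathcal E=\kappa[\mathcal E_1]$. After localizing at $\mathfrak p$, we therefore have $\mathcal I_{j,k}\subset\mathfrak p^2+\mathcal I_{j+1,k}$ for $j\ge2$.

Lift finitely many homogeneous generators of $\operatorname{gr}\mathcal R$ as in Theorem 6.1. Then $\mathcal I_j$ is spanned by monomials in these lifts of total $\eta$-degree at least $j$. So $\mathcal I_{j,k}\subset\mathfrak p^2$ for large $j$.

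It follows that the cotangent space at $\mathfrak p$ is $\mathcal E_1$, of dimension $c$. By flatness of $\mathcal R$ and $\mathcal G_0$, the prime $\mathfrak p$ has height $c$. So $\mathcal X_k$ is regular at the generic point of $Z_k$, and hence along $Z_k$. This completes the proof of Theorem A. ∎

**Proof of Corollary C.** If $X$ is homogeneous, then so are the fibres of $\mathcal X$. There is an $A$-point, as in §7.2. Its orbit map $G_A\to\mathcal X$ is faithfully flat by the fibral criterion. Its stabilizer $\mathcal H$ is therefore flat, and $\mathcal X=G_A/\mathcal H$.

Every spherical system comes from a wonderful variety in characteristic zero [BP]. The charts of §7.2 show that the fibres of its model are wonderful. ∎

## 8. Proof of Theorem B

Suppose such a model exists. Let $K$ be an algebraic closure of the fraction field of the base. The special fibre is geometrically integral, so it defines an invariant valuation $v_n$ of $K(X)$. Its open orbit is $X_n$.

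Let $\sigma$ be a spherical root of type N, and put $J=S^p\cup\operatorname{supp}\sigma$. By §4, $Y=X'^J$ has a double cover by a quadric $\tilde Y$ that is defined over $\mathbb Z$. Let $\tilde z$ be the standard coordinate of $\tilde Y$, and normalize $z_\sigma=\tilde z^2$. Lemma 3.4, (3.2) and (2) give $c_\sigma(X)=0$.

The tangent cone of $\mathcal P(X)$ at $n$ is $\mathcal V(X_n)=\mathcal V$. So $n$ maximizes $\sigma$ on $\mathcal P(X)$, and $n(\sigma)=0$. By uniqueness, the restriction of $v_n$ to $K(Y)$ is the restriction of the valuation defined by the special fibre of $\tilde Y$.

Explicitly, $\tilde Y=\{q=0\}\subset\mathbb P(M)$. Here $(M,q)$ is a split quadratic lattice of even rank, with an invariant vector $e$ such that $q(e)=1$. The double cover is the projection to $Y=\mathbb P(M_K/Ke)$.

Let $\ell$ be the linear form polar to $e$, so that $\ell(e)=2$. Then $\tilde z=\pm\ell/x$, where $x$ is the highest weight linear form, which vanishes on $e$. Choose an integral linear form $y$ with $y(e)=1$. The function $(\ell-2y)/x$ lies in $K(Y)$, and it is congruent to $\tilde z$ modulo $2$.

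Its residue is therefore a $B$-eigenfunction on $X_n$ of weight $-\sigma/2$. Since $\sigma$ is primitive in $\Lambda$, we get $\Lambda(X_n)\ne\Lambda$, a contradiction. ∎
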